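\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs,graphicx}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Gd}{\check G}
\newcommand{\Hd}{\check H}
\newcommand{\Td}{\check T}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\hd}{\check{\mathfrak h}}
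\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\git}{/\!/}

\begin{document}

\title[Geometric Theta Correspondences]{Geometrization of the Theta Correspondences for the Minimal Representations of Types $D$ and $E$: The Unramified Local Setting}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a simple group of type $D$ or $E$. We consider a categorical representation of the loop group of $G$ whose spherical object categorifies the spherical vector of the $p$-adic minimal representation, and we restrict it to a dual pair $H\subset G$. For the pairs $\SO_p\times\SO_q$ with $p,q\geq4$, and for ten exceptional pairs including $G_2\times F_4\subset E_8$, we determine the dg category that this object generates under the Hecke functors of $H$. It is the category of perfect complexes on $\Sigma/K$, where $K\times\SL_2\to\Hd$ is an explicit homomorphism and $\Sigma$ is an explicit graded representation of $K$. In particular, the geometric exceptional theta correspondences realize Arthur functoriality. One argument treats all the pairs. Its main step shows that $\Sigma\git K$ is the semiuniversal deformation of the Kleinian singularity of type $G$, pulled back along the inclusion of Cartan subalgebras given by $H\subset G$.
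\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper determines what happens when a geometrized minimal representation is restricted to a dual pair. Let $G$ be $\SO_{2n}$ or an adjoint group of type $E$, and let $H\subset G$ be one of the dual pairs of Table~\ref{MainTable}. We prove that the following two categories are equivalent:

\vspace{3mm}

i) the category generated, under the Hecke functors of $H$, by the spherical object of the minimal categorical representation of $G(\!(t)\!)$;

\vspace{3mm}

ii) the category of perfect complexes on $\Sigma/K$, where $K$ is a subgroup of the Langlands dual group $\Hd$ and $\Sigma$ is a graded representation of $K$.

\vspace{3mm}

The group $K$ maps to both members of the dual pair on the Langlands dual side. The equivalence therefore expresses the Hecke functors of both members through one group, which is the assertion of theta functoriality. We first recall some background, then state the results and outline the proof.

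\subsection{The Minimal Representation and Its Dual Pairs}

A split $p$-adic group of type $D$ or $E$ has a minimal representation. It is spherical, and its Arthur parameter is the subregular $\SL_2\to\Gd$ \cite{KS,GS}. Its main use is the same as that of the Weil representation: on restriction to a pair of commuting subgroups it produces instances of Langlands functoriality, such as the lifts from $G_2$ to $\mathrm{PGSp}_6$ and to $F_4$. For unramified representations this goes back to Magaard--Savin \cite{MS}, and the matching of Hecke operators is due to Savin--Woodbury \cite{SW}. See \cite{BGS} for recent work on the pairs with a factor $\SL_3$.

For the Weil representation, this picture has been geometrized. Lafforgue and Lysenko constructed the local Weil category \cite{LL1}, and Lysenko proved that geometric theta lifting is compatible with Hecke functors \cite{Ly}. The derived spherical categories have been computed for several classical pairs \cite{BDFRT,BFT,Fu,Me}. These computations are among the basic examples of relative Langlands duality \cite{BZSV}.

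Less is known for the minimal representation. Lafforgue and Lysenko constructed a global sheaf in type $D$ and conjectured that one exists in type $E$ \cite{LL2}. Our starting point is the work of Slipper \cite{Sli}, who gave three equivalent $\mathcal D$-module models of the minimal representation of an even orthogonal group. Those are categorical representations of the finite-dimensional group $G$. Hecke functors, and hence functoriality, appear only after passing to the loop group. Two difficulties then arise. The quasiclassical limit $\overline{\mathbb O}_{\min}$ is singular, so it lies outside the framework of \cite{BZSV}. Moreover, $E_8$ has no parabolic subgroup with abelian unipotent radical, which is what the models of \cite{Sli} are built from.

We avoid both difficulties by using no model at all. A unitary spherical representation is determined by its spherical function. We geometrize that function by a ring object $\cA$ on the affine Grassmannian, namely the one that corresponds under derived Satake to the subregular Slodowy slice.\footnote{In the language of Gaiotto and Witten \cite{GW}, this is the boundary condition $S$-dual to the subregular Nahm pole. The use of ring objects to encode boundary conditions comes from \cite{BFN,BZSV}.} The \textit{minimal category} $\Pi$ is the category of $\cA$-modules, and its spherical object $v$ is the free module (Definition~\ref{MinimalDef}). Proposition~\ref{Decat} checks that the matrix coefficient of $v$ is the spherical function of the minimal representation.

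\subsection{The Dual Data and the Main Theorem}\label{StatementSect}

Each row of Table~\ref{MainTable} specifies a connected semisimple subgroup $H\subset G$, an $\mathfrak{sl}_2$-triple $(e_H,h_H,f_H)$ in $\hd$, and a connected subgroup $K\subset\Hd$ centralizing the triple. The Lie algebra $\fk$ is embedded diagonally, with nonzero projection to every simple factor.\footnote{In the rows with a factor $D_6$, or with $K=\PGL_3$, there is a choice up to an outer automorphism. It is fixed by property (T2) of Section~\ref{TableSect}.} We identify $\hd$ with $\hd^*$ by an invariant form, and put
\begin{equation}\label{SigmaDef}
\Sigma:=e_H+(\hd^{f_H}\cap\fk^\perp),\qquad M:=\Hd\times^K\Sigma .
\end{equation}
Thus $M$ is the Hamiltonian reduction by $K$ of the equivariant Slodowy slice at $e_H$. It is a smooth affine symplectic variety with moment map $\mu[g,\sigma]=\mathrm{Ad}_g\sigma$. Let $\xi_H$ be the cocharacter with derivative $h_H$. We grade $\cO(M)$ and $\cO(\Sigma)$ by the action
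\begin{equation}\label{GradingDef}
t\cdot[g,\sigma]=[\,g\,\xi_H(t),\ t^2\mathrm{Ad}_{\xi_H(t)}^{-1}\sigma\,].
\end{equation}
The symplectic form and $\mu$ have weight $2$. With origin at $e_H$, the space $\Sigma$ is a graded representation of $K$ of the form
\begin{equation}\label{SigmaDecomp}
\Sigma\cong\fk_2\oplus E\oplus F .
\end{equation}
Here $K$ acts trivially on $F$, and a subscript records the degree of the coordinates.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\resizebox{\textwidth}{!}{$
\begin{array}{l|l|l||l|l|l|l}
G&H&\fg/\fh&K&e_H&E&\text{degrees of }F\\ \hline
D_{a+b}&D_a\times D_b&(2a,2b)&\SO_3&(2a-3,1^3),(2b-3,1^3)&\mathbf 3_{2a-2}+\mathbf 3_{2b-2}&4,8,\dots,4a-8;\ 4,8,\dots,4b-8\\
D_{a+b+1}&B_a\times B_b&(2a+1,2b+1)&\SL_2&(2a-2,1^2),(2b-2,1^2)&\mathbf 2_{2a-1}+\mathbf 2_{2b-1}&4,8,\dots,4a-4;\ 4,8,\dots,4b-4\\ \hline
E_6&G_2\times A_2&(7,8)&\SL_3&0&\mathbf 3_2+\mathbf 3^*_2&\\
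E_7&G_2\times C_3&(7,14)&G_2&0&\mathbf 7_2&\\
E_8&G_2\times F_4&(7,26)&G_2&\widetilde A_2&\mathbf 7_6&4\\
E_7&A_1\times F_4&(3,26)&\SL_2&C_3&\mathbf 2_5+\mathbf 2_{11}&4,8,12\\ \hline
E_6&A_1\times A_5&(2,20)&\SO_3&(3,3)&\mathbf 3_4+\mathbf 3_6&4,6\\
E_7&A_1\times D_6&(2,32)&\SO_3&(6,6)&\mathbf 3_6+\mathbf 3_{10}&4,8,12\\
E_8&A_1\times E_7&(2,56)&\SO_3&E_6&\mathbf 3_{10}+\mathbf 3_{18}&4,12,16,24\\ \hline
E_6&A_2\times A_2^2&(3,3,3)+\text{dual}&\PGL_3&0&\mathbf 8_2&\\
E_7&A_2\times A_5&(3,15)+\text{dual}&\PGL_3&(2,2,2)&\mathbf 8_4&4\\
E_8&A_2\times E_6&(3,27)+\text{dual}&\PGL_3&D_4&\mathbf 8_8&4,12
\end{array}$}
\vspace{2mm}
\caption{The dual pairs and their dual data. Here $a,b\geq2$. In type $E$, the element $e_H$ lies in the last factor of $\hd$ and is given by its partition or Bala--Carter label.}\label{MainTable}
\end{table}

For a representation $V$ of $\Hd$, let $\IC_V$ be the corresponding perverse sheaf on the affine Grassmannian $\Gr_H$. Let $V_j$ be the $j$-eigenspace of $h_H$, which is a representation of $K$. Let $\mathscr C_H\subset\Pi^{H[[t]]}$ be the thick subcategory generated by the objects $\IC_V*v$. We regard $\cO(\Sigma)$ as a dg algebra with zero differential.

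\begin{thm}\label{MainThm}
For every pair in Table~\ref{MainTable} there is an equivalence of dg categories
\[
\mathscr C_H\simeq\Perf^K(\cO(\Sigma)).
\]
It sends $v$ to $\cO(\Sigma)$, and it carries the Hecke functor $\IC_V*(-)$ to the tensor product with $\bigoplus_jV_j[j]$. Moreover,
\begin{equation}\label{PlancherelIso}
\bigoplus_{V\in\mathrm{Irr}(\Hd)}\Hom^*(\IC_V*v,\,v)\otimes V\ \cong\ \cO(M)
\end{equation}
as graded $\Hd$-equivariant algebras over $\cO(\hd^*)$.
\end{thm}

In the terminology of \cite{BZSV}, \eqref{PlancherelIso} computes the Plancherel algebra. It exhibits the smooth variety $M$ as the dual of the singular Hamiltonian $H$-variety $\overline{\mathbb O}_{\min}$. When $K$ projects isomorphically onto one factor of $\Hd$, the theorem immediately gives functoriality in its familiar form.

\begin{cor}\label{FunctorialityCor}
Let $(H_1,H_2)$ be one of $(\PGL_3,G_2)$, $(G_2,\mathrm{PGSp}_6)$, $(G_2,F_4)$, $(\PGL_2,F_4)$. Restrict a representation $V$ of $\Hd_2$ along $\Hd_1\times\SL_2\to\Hd_2$. Then the functors $\IC_V*(-)$ and $\bigoplus_j\IC_{V_j}[j]*(-)$ on $\mathscr C_H$ are isomorphic.
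\end{cor}

The link between the two sides is a statement in invariant theory. Write $\fc_G=\ft_G/W_G$, and let $S\subset\gd^*$ be the subregular Slodowy slice. By Brieskorn and Slodowy, $S\to\fc_G$ is the semiuniversal deformation of the Kleinian singularity of type $G$.

\begin{thm}\label{KleinThm}
There is a $\Gm$-equivariant isomorphism $\Sigma\git K\cong S\times_{\fc_G}\fc_H$ over $\fc_H$, where $\fc_H\to\fc_G$ is induced by the inclusion $H\subset G$.
\end{thm}

The left side is defined with no reference to $G$. For the row $A_2\times A_2^2\subset E_6$, a quantum form of this coincidence was found through explicit computation by Cramp\'e, Poulain d'Andecy, and Vinet \cite{CPV}.

\begin{rem}
Our results are local and unramified, and they concern the part of $\Pi^{H[[t]]}$ generated by $v$. We do not compare $\Pi$ with the global sheaf of \cite{LL2}. We make no claim about dual pairs outside Table~\ref{MainTable}, such as $D_4\times D_4\subset E_8$.
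\end{rem}

\subsection{Outline of This Paper}

Section~\ref{MinimalSect} fixes notation and defines $\Pi$.

\vspace{3mm}

Section~\ref{RestrictionSect} treats the automorphic side. It identifies the left side of \eqref{PlancherelIso} with the functions on an $\Hd$-torsor over a large open subset of $S\times_{\fc_G}\fc_H$. The method is Ginzburg's computation of morphisms through global cohomology \cite{G1}. Restriction to subgroups is studied by means of regular centralizers in \cite{G2,GaWe}.

\vspace{3mm}

Section~\ref{GeometrySect} treats the spectral side. By counting symplectic leaves, we show that $\Sigma\git K\to\fc_H$ is a flat deformation of the Kleinian singularity of type $G$.

\vspace{3mm}

Section~\ref{PeriodSect} proves Theorem~\ref{KleinThm}. The period map of the deformation is a linear map $\ft_H\to\ft_G$. The nodes of the singular fibers tell us how the roots of $G$ pull back along it, and this forces it to be the inclusion of the dual pair.

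\vspace{3mm}

Section~\ref{ProofSect} matches the torsors on the two sides, proves a formality statement, and deduces Theorem~\ref{MainThm}. An appendix passes to functions and gives examples.

\section{The Minimal Category}\label{MinimalSect}

\subsection{Regular Centralizers}\label{CentralizerSect}

We work over $\C$. In this subsection and the next, $G$ is any connected semisimple group. We write $T_G$, $W_G$, and $\Phi_G\subset X^*(T_G)=X_*(\Td_G)$ for its maximal torus, Weyl group, and roots. Then $\fc_G=\gd^*\git\Gd$. The group $\Gm$ acts on $\gd^*$ and on $\ft_G$ with weight $2$. After twisting this action by the principal cocharacter $2\rho_G$, it preserves the Kostant slice, which we identify with $\fc_G$.

Let $J_G\to\fc_G$ be the group scheme of centralizers in $\Gd$ of the points of the Kostant slice. There is a canonical $W_G$-equivariant homomorphism
\begin{equation}\label{JtoT}
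J_G\times_{\fc_G}\ft_G\longrightarrow\Td_G\times\ft_G,
\end{equation}
which is an isomorphism over the regular locus. We use the following fact \cite{DG}, \cite[\S2.4]{Ngo}.

\begin{itemize}
\item[(J)] If every root of $G$ is primitive in $X^*(T_G)$, then \eqref{JtoT} identifies sections of $J_G$ over a $\fc_G$-scheme $B$ with $W_G$-equivariant maps $B\times_{\fc_G}\ft_G\to\Td_G$.
\end{itemize}

Suppose that $Y\to B$ is a $\Gd$-torsor with an equivariant map $Y\to\gd^*_{\reg}$. The preimage $P$ of the Kostant slice is a $J_G$-torsor over $B$, and $Y=\Gd\times^{J_G}P$. By \eqref{JtoT}, $P$ induces a $W_G$-equivariant $\Td_G$-bundle on $B\times_{\fc_G}\ft_G$. It is the bundle obtained from the flag variety through the Grothendieck--Springer resolution. We write $L_\lambda$, for $\lambda\in X_*(T_G)$, for the associated line bundles.

\subsection{The Derived Satake Equivalence}

Let $\Sph_G$ be the ind-completion of the dg category of $G[[t]]$-equivariant constructible complexes on $\Gr_G$. One may equally use regular holonomic $\mathcal D$-modules. We need three known results.

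\begin{itemize}
\item[(S1)] There is a monoidal equivalence $\Psi_G$ from the dg category of $\Gd$-equivariant dg modules over $\cO(\gd^*)$, with linear functions in degree $2$, to $\Sph_G$. It sends $U\otimes\cO(\gd^*)$ to $\IC_U$ \cite[Theorem 5]{BF}, \cite[\S12]{AG}, \cite{CR}.
\item[(S2)] On these free modules, the monoidal functor $H^*_{G[[t]]}\circ\Psi_G$ is restriction to the Kostant slice \cite[Theorem 4]{BF}.
\item[(S3)] Over the regular locus of $\ft_G$, the summand of $H^*_{T_G}(\IC_U)=U\otimes\cO(\ft_G)$ attached by localization to the fixed point $t^\lambda$ is the $\lambda$-weight space of $J_G\cong\Td_G$ \cite{BF,YZ}.
\end{itemize}

\noindent We suppress the Koszul signs in (S2).\footnote{They multiply a product by $(-1)^{\epsilon\epsilon'}$, where $\epsilon$ and $\epsilon'$ are the parities of the components of the affine Grassmannian involved. Rescaling the odd part by $\sqrt{-1}$ removes this factor.}

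\subsection{The Minimal Ring Object}\label{RingObjectSect}

We return to the groups of Table~\ref{MainTable}. The variety $\Gd\times S$ is a Hamiltonian $\Gd$-variety, and its moment map $(g,s)\mapsto\mathrm{Ad}_gs$ is smooth. We grade it as in \eqref{GradingDef}, using the subregular cocharacter $\xi_G$.

\begin{definition}\label{MinimalDef}
The \textbf{minimal ring object} is $\cA:=\Psi_G(\cO(\Gd\times S))$. The \textbf{minimal category} $\Pi$ is the category of right $\cA$-modules, under convolution, in sheaves on $\Gr_G$. Its \textbf{spherical object} is $v:=\cA$. We write $\Pi^{H[[t]]}$ for the category of right $\cA$-modules in the ind-completion of the $H[[t]]$-equivariant constructible category of $\Gr_G$.
\end{definition}

Let $P_G\subset\Gd\times S$ be the preimage of the Kostant slice. It is an affine variety, and it is a $J_G$-torsor over the set $S^{\reg}$ of regular elements of $S$. We have $\xi_G(-1)=2\rho_G(-1)$: both elements are trivial unless $G=E_7$, and then both generate the center. Hence $-1\in\Gm$ acts trivially on $P_G$.

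The category $\Pi^{H[[t]]}$ is a left module over $\Sph_H$, and $v$ is a compact object. By (S1), the inner endomorphism algebra of $v$ is an $\Hd$-equivariant dg algebra $\cB$ over $\cO(\hd^*)$. The Barr--Beck theorem gives an equivalence
\begin{equation}\label{BarrBeck}
\mathscr C_H\simeq\Perf^{\Hd}(\cB),
\end{equation}
under which $\IC_V*(-)$ becomes $V\otimes(-)$. Put $R:=H^*(\cB)$. This is the left side of \eqref{PlancherelIso}. If $i:\Gr_H\to\Gr_G$ is the closed embedding, then
\begin{equation}\label{RDef}
\Hom_{\Hd}(V,R)=\Hom^*(\IC_V*v,v)=\Ext^*_{H[[t]]}(\IC_V,i^!\cA).
\end{equation}
The product of $f:i_*\IC_V\to\cA$ and $f':i_*\IC_{V'}\to\cA$ is the composite
\begin{equation}\label{ProductDef}
i_*(\IC_V*\IC_{V'})\xrightarrow{\ 1*f'\ }(i_*\IC_V)*\cA\xrightarrow{\ f*1\ }\cA*\cA\longrightarrow\cA .
\end{equation}

\subsection{Properties of the Table}\label{TableSect}

Let $r$ be the rank of $H$, and let $\iota:\ft_H\to\ft_G$ be the inclusion. Let $\Xi\subset X^*(T_H)$ be the set of extreme weights of $\fg/\fh$. It is a single orbit of $\pm W_H$, and none of its elements is proportional to a root of $H$.

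The last two columns of the table come from the standard branching rules for $\hd$ under $K\times\SL_2$. A summand $\chi\boxtimes\mathrm{Sym}^d\C^2$ contributes $\chi_{d+2}$ to $\hd^{f_H}$, and one copy of $\fk_2$ is then removed. For example,
\[
\mathfrak f_4=(\mathbf{14}\boxtimes\C)\oplus(\mathbf 7\boxtimes\mathrm{Sym}^4\C^2)\oplus(\C\boxtimes\mathrm{Sym}^2\C^2).
\]
The following properties hold in every row, by inspection.

\begin{itemize}
\item[(T1)] We have $\dim E+\dim F=r+2$, and all coordinates of $\Sigma$ have degree at least $2$.
\item[(T2)] Let $\beta$ be a minuscule cocharacter of $K$ if $K=\SO_3$ or $\PGL_3$, and the coroot of a long root otherwise. The nonzero weights of $\beta$ on $E$ are $1,1,-1,-1$. As a cocharacter of $\Td_H$, it belongs to $\Xi$.
\item[(T3)] Any $\mathrm{rk}\,K$ linearly independent weights of $E$ form a basis of $X^*(T_K)$. If $\mathrm{rk}\,K=2$, each weight of $E$ vanishes on a Weyl conjugate of $\beta$.
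\item[(T4)] Every root of $G$ restricts under $\iota$ to an element of $\Phi_H\cup\Xi$. In particular, none restricts to zero. Every root of $H$ is primitive in $X^*(T_H)$.
\end{itemize}

\noindent For the last assertion in type $E$, note that $X^*(T_H)$ is generated by $\Phi_H\cup\Xi$, since $G$ is adjoint.

\section{Restriction to the Dual Pair}\label{RestrictionSect}

\subsection{Morphisms and Global Cohomology}

Put $J:=J_G\times_{\fc_G}\fc_H$. Composing \eqref{JtoT} with $\Td_G\to\Td_H$ gives a map $J\times_{\fc_H}\ft_H\to\Td_H$. It is $W_H$-equivariant, because each element of $W_H$ is the restriction of an element of $W_G$. By (J) and (T4), it defines a $\Gm$-equivariant homomorphism
\begin{equation}
\varphi:J\longrightarrow J_H;
\end{equation}
compare \cite[Proposition 5.4.1]{G2}.

\begin{lem}\label{GinzburgLemma}
Let $V$ and $U$ be representations of $\Hd$ and $\Gd$. Taking cohomology gives an isomorphism
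\[
\Ext^*_{H[[t]]}(\IC_V,i^!\IC_U)\xrightarrow{\ \sim\ }\Hom_J\bigl(V\otimes\cO(\fc_H),\,U\otimes\cO(\fc_H)\bigr),
\]
where $J$ acts on the first argument through $\varphi$.
\end{lem}

\begin{proof}
Put $T:=T_H$ and $A:=\cO(\ft_H)$. It suffices to prove the $T$-equivariant statement and take $W_H$-invariants. Let $\cF:=\IC_V$, and let $\cG$ be the Verdier dual of $\IC_U$. We claim that the cup product
\begin{equation}\label{CupProduct}
H^*_T(\Gr_H,\cF)\otimes_AH^*_T(\Gr_G,\cG)\longrightarrow H^*_T(\Gr_H,\cF\otimes i^*\cG)
\end{equation}
is a surjection of free $A$-modules.

Filter the support of $\cF$ by closed subsets $X_j$ such that each $C_j=X_j\setminus X_{j-1}$ is an Iwahori orbit of $H$. This orbit is an affine space with one fixed point $x_j$. The cohomology sheaves of $\cF$ and of $\cF\otimes i^*\cG$ are constant on each $C_j$, and they have a single parity on each component of $\Gr_H$. So the cohomology of either complex is free, and it is filtered with graded pieces $H^*_{T,c}(C_j,-)$. Moreover,
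\[
H^*_{T,c}(C_j,\cF\otimes i^*\cG)=H^*_{T,c}(C_j,\cF)\otimes_AH^*_T(\cG_{x_j}).
\]
A class in the first factor lifts to a global class vanishing on $X_{j-1}$. A class in the second factor lifts to $H^*_T(\Gr_G,\cG)$, because the intersection cohomology of a Schubert variety surjects onto the stalk at each fixed point \cite{G1,BM}. Thus \eqref{CupProduct} is surjective on every graded piece, which proves the claim.

By Verdier duality, the transpose of \eqref{CupProduct} is the map
\[
\Ext^*_T(\IC_V,i^!\IC_U)\longrightarrow\Hom_A\bigl(H^*_T(\IC_V),H^*_T(\IC_U)\bigr).
\]
This map is therefore injective with torsion-free cokernel, and its image is determined over the fraction field of $A$. By (T4), $T$ and $T_G$ have the same fixed points on $\Gr_G$. By localization, the image then consists of the maps that carry the summand at $t^\lambda$ into the summand at $t^{\iota(\lambda)}$ for all $\lambda$. By (S3), these are the generically $J$-equivariant maps. Since $J$ is flat over $\fc_H$, they are $J$-equivariant.
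\end{proof}

\subsection{The Plancherel Algebra}

Let $P'$ be the $J_H$-torsor over $S^{\reg}\times_{\fc_G}\fc_H$ obtained by pushing out $P_G\times_{\fc_G}\fc_H$ along $\varphi$.

\begin{prop}\label{AutomorphicProp}
We have $R\cong\cO(\Hd\times^{J_H}P')$ as graded $\Hd$-equivariant algebras over $\cO(\hd^*)$. In particular, $-1\in\Gm$ acts on $R$ as the central element $2\rho_H(-1)$ of $\Hd$.
\end{prop}

\begin{proof}
The module $\cO(\Gd\times S)$ is flat over $\cO(\gd^*)$. By Lazard's theorem for graded equivariant modules, it is a filtered colimit of finite sums of shifts of modules $U\otimes\cO(\gd^*)$. The functors in (S2) and in Lemma~\ref{GinzburgLemma} commute with filtered colimits. Hence $H^*_{G[[t]]}(\cA)=\cO(P_G)$ as a ring, and \eqref{RDef} becomes
\[
\Hom_{\Hd}(V,R)=\Hom_J\bigl(V\otimes\cO(\fc_H),\,\cO(P_G\times_{\fc_G}\fc_H)\bigr).
\]
The right side is the space of $J$-equivariant maps $P_G\times_{\fc_G}\fc_H\to V^*$. These are the same as $J_H$-equivariant maps $P'\to V^*$, and so as $\Hd$-equivariant maps $\Hd\times^{J_H}P'\to V^*$.

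This gives an isomorphism of graded representations. It is defined by taking cohomology, so the K\"unneth formula carries \eqref{ProductDef} to the pointwise product of functions. It is natural for the morphisms $\IC_V\to\IC_{V'}[n]$, so by (S2) it is $\cO(\hd^*)$-linear. The last assertion holds because $-1$ acts trivially on $P_G$, and hence on $P'$.
\end{proof}

\section{Geometry of the Dual Space}\label{GeometrySect}

Put $X:=M\git\Hd=\Sigma\git K$. This is a Poisson variety, and $\mu$ induces a map $X\to\fc_H$. Let $M^o\subset M$ be the open set of points whose orbit is closed and free and whose image under $\mu$ is regular. Let $X^o\subset X$ be its image. The moment map is smooth wherever the action is free. So $X^o\to\fc_H$ is smooth, and Hamiltonian reduction gives it a fiberwise symplectic form of weight $2$.

\subsection{Stabilizers and Symplectic Leaves}

\begin{lem}\label{StabilizerLemma}
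A general point of $\Sigma$ has a closed free $K$-orbit. A general point of $\Sigma^\beta$ has a closed orbit with stabilizer $\beta(\Gm)$. Every closed orbit that is not free meets $\Sigma^\beta$.
\end{lem}

\begin{proof}
We may ignore $F$ and write points as $(y,u)\in\fk\oplus E$. At a general point of $\Sigma$ or of $\Sigma^\beta$, the element $y$ is regular semisimple. This reduces the first two assertions to the action of $T_K$ on $E$ or on $E^\beta$. The weights of these spaces are symmetric, so a general orbit is closed. Its stabilizer is the common kernel of the weights. By (T3), this is trivial for $E$ and is $\beta(\Gm)$ for $E^\beta$.

Now let $(y,u)$ have a closed orbit that is not free. Its stabilizer is reductive, so we may assume that it contains an element $s\neq1$ of $T_K$. By (T3), the weights of $E^s$ do not span $\ft_K^*$. After a Weyl conjugation, $\beta$ therefore acts trivially on $E^s$.

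Let $N$ be the identity component of the kernel of the action of $Z_K(s)^\circ$ on $E^s$. It is a normal reductive subgroup containing $\beta(\Gm)$. Write $\fk^s=\mathfrak n\oplus\mathfrak n'$ as a sum of ideals. The group $N$ fixes $u$ and the $\mathfrak n'$-component of $y$. The closure of every adjoint orbit in $\mathfrak n$ meets a Cartan subalgebra fixed by $\beta$. So the closure of $N\cdot(y,u)$, which lies in $K\cdot(y,u)$, meets $\Sigma^\beta$.
\end{proof}

By the lemma and (T1), $\dim X=r+2$. Moreover,
\begin{equation}
X\setminus X^o=Z_1\sqcup Z_2,
\end{equation}
where $Z_1$ is the image of $\Sigma^\beta$, and $Z_2$ consists of the closed free orbits on which $\mu$ is not regular.

\begin{lem}\label{LeafLemma}
The map $Z_1\sqcup Z_2\to\fc_H$ has finite fibers. The set $Z_1$ lies over the hyperplanes $\ker\gamma$ with $\gamma\in\Xi$, and $Z_2$ lies over the hyperplanes $\ker\alpha$ with $\alpha\in\Phi_H$. In particular, $X\setminus X^o$ has dimension at most $r-1$.
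\end{lem}

\begin{proof}
Let $m\in M$ have a closed orbit with stabilizer $L$. Put $Z:=Z_{\Hd}(L)^\circ$ and $N:=N_{\Hd}(L)/L$. Then $Z$ surjects onto $N^\circ$. The Luna stratum of $X$ through $m$ is the quotient of an open subset of $M^L$ by a free action of $N$ \cite{Luna}. The variety $M^L$ is symplectic, and the Hamiltonian vector fields of invariant functions are tangent to it. So the bracket of $X$ restricts to the reduced bracket on the stratum.

The symplectic leaves of the stratum are therefore the components of the reductions at coadjoint $Z$-orbits. The leaf through $m$ has dimension
\begin{equation}\label{LeafDim}
\dim_mM^L-2\dim N+\dim(Z\cdot\mu(m)).
\end{equation}
There are finitely many strata, and a fiber of $\hd^*\to\fc_H$ meets $\mathrm{Lie}(Z)^*$ in finitely many $Z$-orbits. Hence each fiber of $X\to\fc_H$ is a finite union of leaves. For the first assertion it remains to show that the bracket vanishes on $Z_1\sqcup Z_2$.

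By \eqref{SigmaDecomp}, we have an isomorphism of $L$-modules
\begin{equation}\label{TangentSpace}
T_mM\cong\hd\oplus E\oplus F .
\end{equation}
On $Z_2$ we have $L=1$, and the orbit of $\mu(m)$ has dimension at most $\dim\Hd-r-2$. Since $\dim M=\dim\Hd+r+2$, the number \eqref{LeafDim} is at most $0$. At a general point of $Z_1$ we have $L=\beta(\Gm)$ and $\dim N=\dim Z-1$. By (T2), $\dim_mM^L=\dim Z+r-2$. The orbit has dimension at most $\dim Z-r$, so again \eqref{LeafDim} is at most $0$. As $Z_1$ is irreducible, the bracket vanishes on all of it.

A point of $\Sigma^\beta$, viewed in $\hd^*$, is fixed by $\beta$ and orthogonal to $\fk$. Its semisimple part is therefore conjugate to an element of $\ker\beta\subset\ft_H$. This proves the assertion about $Z_1$, and the one about $Z_2$ is clear.
\end{proof}

\begin{cor}\label{HartogsCor}
We have $\cO(M^o)=\cO(M)$.
\end{cor}

\begin{proof}
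The group $K$ is connected and has no nontrivial characters. So a $K$-stable prime divisor in the vector space $\Sigma$ is the zero set of an invariant, and it maps onto a divisor of $X$. By Lemma~\ref{LeafLemma}, $M\setminus M^o$ thus contains no divisor.
\end{proof}

\subsection{The Central Fiber}

The Hilbert series of $\cO(\fk_2\oplus E)^K$ is known in each case. It has the form $(1+t^{h})/\prod_{d\in D}(1-t^d)$, with the following values.
\[
\begin{array}{l|l|l|l}
K&E&D&h\\ \hline
\SO_3&\mathbf 3_k+\mathbf 3_l&4,\ 2k,\ 2l,\ k+2,\ l+2,\ k+l&k+l+2\\
\SL_2&\mathbf 2_k+\mathbf 2_l&4,\ 2k+2,\ 2l+2,\ k+l&k+l+2\\
\PGL_3&\mathbf 8_k&4,\ 6,\ 2k,\ 3k,\ k+2,\ k+4,\ 2k+2,\ 2k+4&3k+6\\
\SL_3&\mathbf 3_2+\mathbf 3^*_2&4,\ 4,\ 6,\ 6,\ 8,\ 12&12\\
G_2&\mathbf 7_k&4,\ 12,\ k+6,\ 2k,\ 2k+4,\ 2k+8,\ 3k+6&3k+12
\end{array}
\]
The first line records the inner products and the determinant of three vectors in $\C^3$. The third is the ring of invariants of two traceless $3\times3$ matrices \cite{Te}. For the others, see \cite[\S4.1, \S7.1]{HMT}.

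Adjoin to $D$ the degrees of $F$, and remove the degrees of the generators of $\cO(\fc_H)$, which are twice the degrees of $W_H$. In every row of Table~\ref{MainTable}, two degrees $d_1,d_2$ remain, and
\begin{equation}\label{KleinDegrees}
(d_1,d_2,h)=(4,2n-4,2n-2),\quad(6,8,12),\quad(8,12,18),\quad(12,20,30)
\end{equation}
according as $G$ has type $D_n$, $E_6$, $E_7$, or $E_8$. For example, for $G_2\times F_4$ we remove $4,12$ and $4,12,16,24$ from the list $4,12,12,12,16,20,24,4$. The triples \eqref{KleinDegrees} are the degrees of Klein's generators for the singularity of type $G$, and $h$ is the Coxeter number of $G$.

\begin{prop}\label{CentralFiberProp}
The map $X\to\fc_H$ is flat. Its fiber $X_0$ over $0$ is $\Gm$-equivariantly isomorphic to the Kleinian singularity of type $G$.
\end{prop}

\begin{proof}
By Lemma~\ref{LeafLemma}, all fibers have dimension $2$. The variety $X$ is Cohen--Macaulay by the Hochster--Roberts theorem. So the map is flat, and $X_0$ is Cohen--Macaulay with Hilbert series $(1+t^h)/(1-t^{d_1})(1-t^{d_2})$.

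The set $X_0\setminus X^o$ is finite and $\Gm$-stable, so it is the vertex. Thus $X_0$ is normal, and its canonical module is generated by a $2$-form of weight $2$. By the criterion of Flenner and Watanabe \cite{Wa}, $X_0$ has rational singularities. Being Gorenstein, it is $\C^2/\Gamma$ for a finite group $\Gamma\subset\SL_2$.

A finite cover of $\Gm$ acts on $\C^2$, linearly in suitable coordinates, and commutes with $\Gamma$. If $\Gamma$ were abelian, the product of two eigencoordinates would be an invariant whose degree is the weight $2$ of the symplectic form. The Hilbert series excludes this. So $\Gamma$ is irreducible, and the grading is the standard one. The Hilbert series \eqref{KleinDegrees} are pairwise distinct, so they determine $\Gamma$.
\end{proof}

\section{The Period Map}\label{PeriodSect}

We use the following facts about the subregular slice \cite{Slo1,Slo2}. The map $S\to\fc_G$ is semiuniversal among $\Gm$-equivariant deformations, and its smooth locus is $S^{\reg}$. The Grothendieck--Springer resolution restricts to a simultaneous resolution $\widehat S\to S\times_{\fc_G}\ft_G$, which is topologically trivial over $\ft_G$. The map $\lambda\mapsto c_1(L_\lambda)$ identifies $\ft_G$ with $H^2(\widehat S_y,\C)$ for every $y\in\ft_G$. Under the dual identification, the exceptional curves of $\widehat S_y$ form a basis of the root system $\{\delta\in\Phi_G:\delta(y)=0\}$.

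\subsection{Linearity}

The next lemma is the Duistermaat--Heckman formula in our setting. We state it for $H$, and we will also apply it to $G$.

\begin{lem}\label{DHLemma}
Let $Y$ be a smooth affine Hamiltonian $\Hd$-variety with a commuting $\Gm$-action for which $\omega$ and $\mu$ have weight $2$. Let $\ft^o\subset\ft_H^{\reg}$ be the complement of finitely many hyperplanes in $\ft_H$, and suppose that $\Td_H$ acts freely on $\mu^{-1}(\ft^o)$. For $x\in\ft^o$, the reduced form on $\mu^{-1}(x)/\Td_H$ has class $\kappa\,c_1(L_x)$. Here $c_1(L_x)$ is defined by linearity in $x$, and $\kappa\neq0$ is an absolute constant.
\end{lem}

\begin{proof}
The variety $\mu^{-1}(\ft^o)$ is symplectic, and it is a torus bundle over an affine base. Choose a $\Gm$-invariant algebraic connection $\eta$. For the appropriate sign, the closed form $\omega\pm d\langle\mu,\eta\rangle$ descends to the base. It has nonzero weight, so it is exact by Cartan's formula. On the fiber over $x$, the reduced form is therefore cohomologous to $\mp\langle x,d\eta\rangle$.
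\end{proof}

By Proposition~\ref{CentralFiberProp}, there are a $\Gm$-equivariant map $\psi:\fc_H\to\fc_G$ and a $\Gm$-equivariant isomorphism $X\cong S\times_{\fc_G,\psi}\fc_H$. The torsor $M^o\to X^o$ defines line bundles $L^M_\lambda$ on $\widetilde X^o:=X^o\times_{\fc_H}\ft_H$, as in Section~\ref{CentralizerSect}.

\begin{lem}\label{LinearLemma}
After composing $X\to S$ with an element of $\Gm$, the map $\psi$ is induced by a linear map $\pi:\ft_H\to\ft_G$. Moreover, $c_1(L^M_\lambda)=\pi(\lambda)$ in the cohomology of a general fiber $\widehat S_{\pi(x)}$.
\end{lem}

\begin{proof}
There are two fiberwise symplectic forms on $X^o$, one from $M$ and one from $\Gd\times S$. Their ratio is a unit on $X^o$, hence on the normal cone $X$, and so it is constant.

Let $x$ vary in a small ball that avoids the hyperplanes of Lemma~\ref{LeafLemma}. The fibers $X_x$ are smooth, so $\psi$ has a holomorphic lift $x\mapsto y(x)\in\ft_G^{\reg}$. This identifies $H^2(X_x,\C)$ with $\ft_G$. The classes $c_1(L^M_\lambda)$ are locally constant, so they define a linear map $\pi$. Applying Lemma~\ref{DHLemma} to both $M$ and $\Gd\times S$ gives $y(x)=c\,\pi(x)$ for a constant $c\neq0$. The action of $\Gm$ on $S$ rescales $y$ and does not change the identification of cohomology groups. So we may take $c=1$.
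\end{proof}

Put $\widehat X:=\widehat S\times_{\ft_G,\pi}\ft_H$. This is a smooth variety, projective over $\widetilde X:=X\times_{\fc_H}\ft_H$. It contains $\widetilde X^o$ as an open subset, and by Lemma~\ref{LeafLemma} the complement has codimension at least $2$. Thus $\widehat X\to\widetilde X$ is a small resolution, and each $L^M_\lambda$ extends uniquely to $\widehat X$. Its degree on an exceptional curve of class $\delta$ is $\delta(\pi(\lambda))$.

\subsection{The Nodes}

\begin{lem}\label{NodeLemma}
For every $\delta\in\Phi_G$, we have $\delta\circ\pi\in\Phi_H\cup\Xi$.
\end{lem}

\begin{proof}
The general fiber of $X\to\fc_H$ is smooth, so $\delta\circ\pi\neq0$. Let $x$ be a general point of the hyperplane $\ker(\delta\circ\pi)$. It suffices to show that over each singular point $z$ of $X_x$ there is a single exceptional curve, and that its class pulls back to an element of $\Phi_H\cup\Xi$. Indeed, the roots vanishing at $\pi(x)$ then form a product of systems $A_1$, so one of $\pm\delta$ is such a class.

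Recall that the threefold node $\C^4\git\Gm$, with weights $1,1,-1,-1$, has class group $\mathbb Z$. Its product with a smooth variety has exactly two small projective resolutions. In both, the exceptional fibers are lines on which a generator of the class group has degree $\pm1$.

\textit{Suppose that $z\in Z_1$.} By Lemma~\ref{LeafLemma}, our hyperplane is the kernel of an element of $\Xi$, so $x$ is regular for $H$. The set $Z_1$ is irreducible of dimension at most $r-1$, and $x$ is general in a hyperplane. So $z$ is a general point of $Z_1$. Over $\ft_H^{\reg}$ we have $\widetilde X=\mu^{-1}(\ft_H^{\reg})\git\Td_H$.

Choose $m\in\mu^{-1}(x)$ over $z$ with closed orbit. Its stabilizer lies in $\Td_H$, and by Lemma~\ref{StabilizerLemma} it is $\gamma(\Gm)$ for some $\gamma\in W_H\beta\subset\Xi$. By \eqref{TangentSpace} and (T2), the nonzero weights of $\gamma$ on $T_m\,\mu^{-1}(\ft_H^{\reg})$ are $1,1,-1,-1$. By Luna's slice theorem, $\mu^{-1}(\ft_H^{\reg})$ is \'etale locally
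\[
\Td_H\times^{\gamma(\Gm)}(\C^4\times\C^{r-1}).
\]
So $\widetilde X$ is locally the product of a node with $\C^{r-1}$, and $L^M_\lambda$ is $\gamma(\lambda)$ times a generator of the class group. The class of the exceptional curve therefore pulls back to $\pm\gamma$.

\textit{Suppose that $z\in Z_2$.} Then $x$ is general in $\ker\alpha$ for some $\alpha\in\Phi_H$. A non-regular element of $\hd^*$ over $x$ is semisimple, with centralizer of semisimple rank one. At the points over $z$, both maps
\[
\widetilde X\longleftarrow M\times_{\fc_H}\ft_H\longrightarrow\hd^*\times_{\fc_H}\ft_H
\]
are smooth. The variety on the right is locally the product of a smooth variety with the node $\{(y,c)\in\mathfrak{sl}_2\times\C:\det y=-c^2\}$. The Grothendieck--Springer resolution is one of its small resolutions, and $L_\lambda$ has degree $\pm\alpha(\lambda)$ on the exceptional line. So the class of the exceptional curve pulls back to $\pm\alpha$.
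\end{proof}

\subsection{Recovering the Dual Pair}

\begin{lem}\label{RigidityLemma}
Let $\pi:\ft_H\to\ft_G$ be a linear map with the following properties:
\begin{itemize}
\item[(a)] for each $w\in W_H$ there is $w'\in W_G$ with $\pi w=w'\pi$;
\item[(b)] $\delta\circ\pi\in\Phi_H\cup\Xi$ for all $\delta\in\Phi_G$.
\end{itemize}
Then $\pi=\sigma\circ\iota$ for some automorphism $\sigma$ of $\Phi_G$.
\end{lem}

\begin{proof}
The map $\iota$ also satisfies (a) and (b). Normalize the form on $\ft_G$ so that roots have square length $2$, and identify roots with coroots. Put $q(x):=(\pi x,\pi x)$. This form is $W_H$-invariant, so the simple factors of $\ft_H$ are orthogonal for it.

\textit{Step 1: the roots of $H$.} Let $\delta_1,\dots,\delta_k$ be the roots of $G$ that pull back to a given $\alpha\in\Phi_H$. They are mutually orthogonal, because neither $0$ nor $2\alpha$ lies in $\Phi_H\cup\Xi$. An element $w'$ attached to $s_\alpha$ by (a) fixes $\pi(\ker\alpha)$ pointwise. The roots vanishing on this subspace are the $\pm\delta_j$, so $w'$ is a product of some of the $s_{\delta_j}$. It changes the sign of every $\delta_j\circ\pi$, so it is the product of all of them. Hence
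\begin{equation}\label{CorootImage}
\pi(\alpha^\vee)=\delta_1+\dots+\delta_k,\qquad k=q(\alpha^\vee)/2 .
\end{equation}

\textit{Step 2: the multiplicities.} By (a), each element of $\Xi$ is the pullback of the same number $m$ of roots. Let $x$ lie in a simple factor of $\ft_H$ with Coxeter number $h'$. By \eqref{CorootImage},
\[
2h\,q(x)=\sum_{\delta\in\Phi_G}\delta(\pi x)^2=m\sum_{\gamma\in\Xi}\gamma(x)^2+\sum_{\alpha\in\Phi_H}\frac{q(\alpha^\vee)}2\,\alpha(x)^2 .
\]
The last sum equals $2h'q(x)$, and $h'<h$ in every row. So $q$ is $m$ times a form that does not depend on $\pi$. By \eqref{CorootImage}, all multiplicities are then $m$ times numbers that do not depend on $\pi$. They add up to $|\Phi_G|$, which determines $m$. We conclude that $\pi$ and $\iota$ induce the same form on $\ft_H$ and the same multiset of restricted roots. In particular, $\pi$ is injective.

\textit{Step 3: extension.} If $H$ and $G$ have the same rank, then $\pi\iota^{-1}$ permutes $\Phi_G$ and we are done. Five rows remain.

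For $B_a\times B_b$, the image of $\pi$ is a hyperplane. The elements of $\Xi$ and the long roots of $H$ have square length $2$, so the roots above them lie in that hyperplane. Above each short root lie two roots, whose normal components must be opposite. So either isometric extension of $\pi\iota^{-1}$ to $\ft_G$ preserves $\Phi_G$.

For $G_2\times C_3$ and $G_2\times F_4$, the long roots of $H$ have $k=1$. By \eqref{CorootImage} they give a subsystem $A_2\times A_1^3\subset E_7$ or $A_2\times D_4\subset E_8$. All subsystems $A_2$ are conjugate, with orthogonal complement $A_5$ or $E_6$. Subsystems $A_1^3\subset A_5$ and $D_4\subset E_6$ are also unique up to conjugacy. So we may assume that $\pi$ and $\iota$ give the same subsystem. Its automorphism group is $W_H$, and (a) finishes the argument.

For $A_1\times F_4$, the same reasoning applied to $D_4\subset E_7$ lets us assume that $\pi=\iota$ on the factor $F_4$. The roots orthogonal to this $D_4$ form a system $A_1^3$. The root of the factor $A_1$ has $k=3$, so \eqref{CorootImage} determines $\pi$ up to $W(A_1^3)$.

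For $G_2\times A_2$, we may likewise assume that $\pi=\iota$ on the factor $G_2$. The orthogonal roots form a system $A_2'\times A_2''$. The roots of the factor $A_2$ have $k=2$, so on this factor $\pi$ is a pair of isomorphisms onto $A_2'$ and $A_2''$. Modulo Weyl groups it equals $(\pm\iota',\pm\iota'')$, where $\iota=(\iota',\iota'')$. A root lying above $\Xi$ has minuscule components $\omega',\omega''$ in these two systems, and by (b) for $\iota$ their sum is a root of $A_2$. Then $\omega'-\omega''$ is not in the root lattice, so (b) excludes mixed signs. If both signs are negative, then $\pi=-\iota w$ with $w=-1\in W(G_2)$, and we conclude by (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{KleinThm}]
The map $\pi$ of Lemma~\ref{LinearLemma} satisfies (a) because it induces $\psi$, and it satisfies (b) by Lemma~\ref{NodeLemma}. So $\pi=\sigma\iota$. Changing $\pi$ by an element of $W_G$ only changes the chosen lift of $\psi$. A diagram automorphism is induced by an automorphism of $\gd$ that fixes the subregular triple, and we may compose $X\to S$ with it. Thus we can arrange that $\pi=\iota$ in Lemma~\ref{LinearLemma}.
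\end{proof}

From now on we fix the isomorphism $X\cong S\times_{\fc_G}\fc_H$ for which $\pi=\iota$.

\section{Proof of the Main Theorem}\label{ProofSect}

\subsection{Comparison of Torsors}

The set $X^o$ lies in the smooth locus of $X\to\fc_H$, so it is contained in $S^{\reg}\times_{\fc_G}\fc_H$. We therefore have two $\Gm$-equivariant $J_H$-torsors over $X^o$. One is the torsor $P'$ of Proposition~\ref{AutomorphicProp}. The other is the torsor $P$ with $M^o=\Hd\times^{J_H}P$.

\begin{prop}\label{TorsorProp}
The torsors $P$ and $P'$ over $X^o$ are $\Gm$-equivariantly isomorphic. Consequently, $R\cong\cO(M)$ as graded $\Hd$-equivariant algebras over $\cO(\hd^*)$.
\end{prop}

\begin{proof}
The line bundles attached to $P$ and $P'$ are $L^M_\lambda$ and $L_{\iota(\lambda)}$. By Lemma~\ref{LinearLemma}, their extensions to $\widehat X$ have the same first Chern class. The action of $\Gm$ contracts $\widehat X$ onto the exceptional curves of its central fiber, so the fixed components are points and projective lines. The Bia{\l}ynicki-Birula decomposition then gives a paving of $\widehat X$ by affine spaces, and $\mathrm{Pic}(\widehat X)$ injects into $H^2(\widehat X,\C)$. Hence $L^M_\lambda\cong L_{\iota(\lambda)}$ for all $\lambda$.

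Let $Q$ be the $J_H$-torsor of isomorphisms from $P$ to $P'$. We have shown that the induced $\Td_H$-bundle on $\widetilde X^o$ has a section $u$. By (J), sections of $Q$ are the $W_H$-invariant sections of this bundle. All units on $\widetilde X^o$ extend to $\widehat X$ and are constant. So for each simple root $\alpha$ of $H$ we have $s_\alpha(u)=c_\alpha u$ with $c_\alpha\in\Td_H$.

The points of $X_0\setminus\{0\}$ give points of $\widetilde X^o$ fixed by $W_H$. \'Etale locally near such a point, $u$ is a multiple of an invariant section. Evaluating at the point shows that $c_\alpha=s_\alpha(\tau)\tau^{-1}$ for some $\tau\in\Td_H$ independent of $\alpha$. Then $\tau^{-1}u$ is invariant, so $Q$ has a section. The sections of $Q$ form a torsor under the finite group $\Td_H^{W_H}$, so each of them is fixed by $\Gm$.

The complement of $X^o$ has codimension at least $2$. Proposition~\ref{AutomorphicProp} and Corollary~\ref{HartogsCor} now give
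\[
R\cong\cO\bigl(\Hd\times^{J_H}P'|_{X^o}\bigr)\cong\cO(M^o)=\cO(M).\qedhere
\]
\end{proof}

\subsection{Formality}

This proves \eqref{PlancherelIso}. To obtain an equivalence of dg categories, we must show that $\cB$ is determined by its cohomology. This turns out to follow from the symplectic structure.

\begin{prop}\label{FormalityProp}
The algebra $\cB$ is formal as an $\Hd$-equivariant dg algebra over $\C$.
\end{prop}

\begin{proof}
Since $\Hd$ is reductive, $\cB$ has an equivariant minimal $A_\infty$-model $(\cO(M),m_2,m_3,\dots)$, where $m_k$ has degree $2-k$. By Proposition~\ref{AutomorphicProp}, parity is given by a central element of $\Hd$. So equivariant cochains of odd degree vanish, and $m_k=0$ for odd $k$.

Suppose that $m_3=\dots=m_{k-1}=0$, with $k\geq4$ even. Then $m_k$ is a Hochschild cocycle of even degree. By the Hochschild--Kostant--Rosenberg theorem, its class is an $\Hd$-invariant $k$-vector field $\theta$ on $M$ of weight $2-k$. If $\theta=0$, an equivariant $A_\infty$-isomorphism removes $m_k$ and does not change the lower operations. By induction on $k$, it suffices to show that $\theta=0$.

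Let $y\in\hd$, and put $\mu_y:=\langle\mu,y\rangle$. Because $\cB$ is an algebra over $\cO(\hd^*)$, the function $\mu_y$ extends to a Hochschild cocycle $\mu_y+c_1+c_2+\cdots$ of the $A_\infty$-algebra, where $c_j$ has $j$ inputs. The part of the cocycle equation with $k-1$ inputs reads
\[
[m_k,\mu_y]+[m_2,c_{k-2}]=0 .
\]
Hence the contraction of $\theta$ with $d\mu_y$ vanishes.

Use the symplectic form to turn $\theta$ into a $k$-form. This form has weight $(2-k)+2k=k+2$. It is $\Hd$-invariant, and we have just shown that its contraction with every vector field coming from $\hd$ is zero. So its pullback to $\Hd\times\Sigma$ comes from a $k$-form on $\Sigma$ of weight $k+2$. By (T1), a nonzero $k$-form on $\Sigma$ has weight at least $2k$, and $2k>k+2$. Therefore $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
By \eqref{BarrBeck} and Propositions~\ref{TorsorProp} and~\ref{FormalityProp}, we have $\mathscr C_H\simeq\Perf^{\Hd}(\cO(M))$, and $\IC_V$ acts by $V\otimes(-)$. By \eqref{SigmaDef} and \eqref{GradingDef}, restriction to $\Sigma\subset M$ identifies graded $\Hd$-equivariant $\cO(M)$-modules with graded $K$-equivariant $\cO(\Sigma)$-modules, the grading being shifted by the cocharacter $\xi_H$. It therefore identifies the two categories of perfect dg modules. Under this identification, $V$ becomes $\bigoplus_jV_j[j]$. The sign of the shift is immaterial, because $V_j\cong V_{-j}$ as representations of $K$.
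\end{proof}

\section{Appendix: Spherical Functions and Examples}

\subsection{Passage to Functions}

For a graded vector space, let $\mathrm{hs}$ denote its Hilbert series evaluated at $t=q^{-1/2}$. For a coweight $\lambda$ of $G$, let $i_\lambda$ be the inclusion of $t^\lambda$ into $\Gr_G$. The normalized matrix coefficient of $v$ is
\[
\phi(\lambda):=\mathrm{hs}\,H^*_{T_G}(i_\lambda^!\cA)\big/\mathrm{hs}\,H^*_{T_G}(i_0^!\cA).
\]
We view it as a bi-invariant function on the split form of $G$ over a local field with residue field $\mathbb F_q$. Let $\tau_V$ be the Hecke operator whose Satake transform is the character $\chi_V$.

\begin{prop}\label{Decat}
The function $\phi$ is the spherical function of the minimal representation. If $v_0$ is a unit spherical vector of that representation, then for every representation $V$ of $\Hd$,
\[
\langle\tau_Vv_0,v_0\rangle=\int_{K_c}\chi_V\bigl(k\,\xi_H(q^{1/2})\bigr)\,d\nu(k).
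\]
Here $K_c\subset K$ is a maximal compact subgroup, and $\nu$ is the probability measure proportional to $\prod_d\det(1-q^{-d/2}k\mid\Sigma_d)^{-1}dk$.
\end{prop}

\begin{proof}
As in Lemma~\ref{GinzburgLemma}, parity shows that the Iwahori orbits $C$ filter $\Ext^*_{T_G}(\IC_U,\IC_{U'})$, and the filtration passes to the colimit $\cA$. The piece attached to $C\ni t^\lambda$ is the tensor product of the dual of the stalk of $\IC_U$ with $H^*_{T_G}(i_\lambda^!\cA)[2\dim C]$. Also, $\Ext^*_{G[[t]]}(\IC_U,\cA)=U^*\otimes\cO(S)$, where $U^*$ is graded by $\xi_G$. By induction on $\lambda$, the series defining $\phi$ therefore converge, and the costalks, being flat and bounded below, are free over $\cO(\ft_G)$.

The stalks of $\IC_U$ give the values of $\tau_U$ \cite{Lus}, and $C$ has $q^{\dim C}$ points. Hence
\[
\sum_{x\in\Gr_G(\mathbb F_q)}\tau_U(x)\phi(x)=\frac{\mathrm{hs}\,(U^*\otimes\cO(S))}{\mathrm{hs}\,\cO(S)}=\chi_U\bigl(\xi_G(q^{1/2})\bigr).
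\]
These identities characterize the spherical function with subregular parameter.

By freeness, the ratio defining $\phi$ is unchanged when $T_G$ is replaced by $T_H$. The same count on $\Gr_H$ gives
\[
\langle\tau_Vv_0,v_0\rangle=\mathrm{hs}\,\Hom_{\Hd}(V,R)\big/\mathrm{hs}\,R^{\Hd}.
\]
Now apply \eqref{PlancherelIso} and Molien's formula.
\end{proof}

In particular, Theorem~\ref{MainThm} recovers the matching of Hecke operators of \cite{SW} on the spherical vector. The trivial summand $F$ cancels from $\nu$, and $\fk_2$ contributes the Plancherel density. The summand $E$ contributes a product of local $L$-factors.

\subsection{\texorpdfstring{The Pair $G_2\times F_4$}{The Pair G2 x F4}}

Here $\Sigma=(\mathfrak g_2)_2\oplus\mathbf 7_6\oplus\C_4$. The $26$-dimensional representation of $F_4$ restricts to $(\mathbf 7\boxtimes\mathrm{Sym}^2\C^2)\oplus(\C\boxtimes\mathrm{Sym}^4\C^2)$. So Corollary~\ref{FunctorialityCor} gives
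\[
\IC_{\mathbf{26}}*v\ \cong\bigoplus_{j=0,\pm2}\IC_{\mathbf 7}*v\,[j]\ \oplus\bigoplus_{j=0,\pm2,\pm4}v\,[j].
\]
Theorem~\ref{KleinThm} says that the $G_2$-invariants of the Slodowy slice of type $\widetilde A_2$ in $\mathfrak f_4$ form a six-parameter deformation of $x^2+y^3+z^5=0$.

\subsection{\texorpdfstring{The Pairs $G_2\times\mathrm{PGSp}_6$ and $\PGL_3\times G_2$}{The Pairs G2 x PGSp6 and PGL3 x G2}}

In these rows $e_H=0$, so no shifts occur and $M$ is a cotangent bundle. The dual of the minimal representation of $E_7$ is $T^*\mathrm{Spin}_7$, with $\mathrm{Spin}_7$ acting on one side and $G_2$ on the other. The dual of the minimal representation of $E_6$ is $T^*G_2$, with $G_2$ acting on one side and $\SL_3$ on the other. These are the exceptional counterparts of $T^*\SO_{2n+1}$, which is the dual of the Weil representation for the pair $\SO_{2n}\times\mathrm{Sp}_{2n}$ \cite{Me}.

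\end{document}
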